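# The limiting distribution of zeta sums and character sums of almost every length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, unconditionally, the limiting distribution of $\sum_{n\le x}n^{it}$ and of $\sum_{n\le x}\chi(n)$ for almost every length $x$ up to the conductor, on a logarithmic scale. It is the law predicted by the Steinhaus model: a complex Gaussian whose random variance is given by critical multiplicative chaos. Away from a narrow window around the square root of the conductor, at most $H^{o(1)}$ of any $H$ consecutive dyadic ranges are exceptional. We deduce asymptotic formulae for the low moments at the remaining lengths. We also prove that, for almost every individual $t$ or $\chi$, the normalised sums are Gaussian as the length varies.

## 1. Introduction

Write $\log_k$ for the iterated logarithm. Let $q$ be large, and choose $f$ at random from one of two families:

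* **(Z)** $f(n)=n^{it}$, with $t$ uniform in $[0,q]$;
* **(C)** $f=\chi$, uniform among the characters modulo the prime $q$.

The work of Granville and Soundararajan [GS] on character sums, and of Dong, Wang and Zhang [DWZ] on zeta sums, models $f$ by a Steinhaus function $\alpha$. This is the completely multiplicative function whose values $\alpha(p)$ are independent and uniform on the unit circle. We ask whether this model gives the true distribution of the sums.

### Previous results

Harper [H1] proved that $\sum_{n\le x}\alpha(n)$ has typical size $\sqrt x/(\log_2x)^{1/4}$. After work of Saksman and Webb [SW] and Hardy [Ha], Gorodetsky and Wong found its limit law. Define
$$m_z^f(du)=\frac{\sqrt{\log_2z}}{2\pi}\prod_{p\le z}\frac{1-1/p}{|1-f(p)p^{-1/2-iu}|^2}\,\frac{du}{1/4+u^2},\qquad V_z(f)=m_z^f(\mathbb R).$$
Let $\gamma_v$ be the rotation-invariant complex Gaussian law with mean square $v$.

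**Theorem GW** ([GW, Theorem 1.1, Corollary 1.2, Theorem 1.3]). *There is a random non-atomic measure $m_\infty$, of total mass $V_\infty\in(0,\infty)$ almost surely, such that $\int\psi\,dm_z^\alpha\to\int\psi\,dm_\infty$ in probability as $z\to\infty$, for every bounded continuous $\psi$. Moreover, $(\log_2x)^{1/4}x^{-1/2}\sum_{n\le x}\alpha(n)$ converges in distribution to $\mathcal L:=\mathbb E\,\gamma_{V_\infty}$.*

For the arithmetic families put
$$L=\min(x,q/x),\qquad Z_f(x)=\frac{(\log_2L)^{1/4}}{\sqrt x}\sum_{n\le x}f(n).$$
Harper [H2, Theorems 1 and 2] proved in both families that, for $L\ge3$,
$$\mathbb E|Z_f(x)|^{2\lambda}\ll_\lambda1\qquad(0<\lambda<1).\tag{1.1}$$
Improving on La Bretèche, Munsch and Tenenbaum [BMT], he recently proved matching lower bounds for $x\le q^{0.499}$ [H3]. He also announces there an extension to $x\le0.99q$ for characters.

Sharper information has been available when $L$ is small. Hussain [Hu] found the limit law of character sums with $x\asymp q$. Dong, Wang, Zhang and Zhao [DWZZ] compare both families directly with the model when $L\le\exp((\log q)^c)$, for a small $c>0$. To our knowledge, no limit law and no asymptotic formula in (1.1) were known when $L$ is a power of $q$. There, orthogonality gives only finitely many moments, and these are dominated by rare events.

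### New results

Let $d_{\rm BL}$ be the bounded Lipschitz metric on probability laws on $\mathbb C$. We consider lengths satisfying
$$3\le L\le q^{1/2-1/\log_2q}.\tag{1.2}$$
This includes $x=q^\theta$ for all $\theta\in(0,1)$ outside a set of measure $o(1)$.

**Theorem 1.** *Let $0<\varepsilon<1$, and consider either family. Call an integer $k$ exceptional if*
$$d_{\rm BL}(\operatorname{Law}Z_f(x),\mathcal L)>\varepsilon$$
*for some $x\in[2^k,2^{k+1})$ satisfying (1.2). Among any $H$ consecutive integers, at most $C_\varepsilon H^\varepsilon$ are exceptional. The constant $C_\varepsilon$ is independent of $q$.*

**Corollary.** *There are sets $\mathcal X_q$, each a union of at most $(\log q)^{o(1)}$ dyadic intervals, with the following property. As $q\to\infty$, uniformly for $x\notin\mathcal X_q$ satisfying (1.2), the law of $Z_f(x)$ tends to $\mathcal L$, and for fixed $0<\lambda<1$,*
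$$\mathbb E\Big|\sum_{n\le x}f(n)\Big|^{2\lambda}\sim\Gamma(1+\lambda)\,\mathbb E[V_\infty^\lambda]\Big(\frac{x}{\sqrt{\log_2L}}\Big)^\lambda .$$

To deduce this, let $\varepsilon\to0$ slowly and use (1.1) for uniform integrability. Since $\mathcal L(\{0\})=0$, at these lengths almost all of the sums, and not merely a positive proportion, have size $\sqrt x/(\log_2L)^{1/4}$ up to an arbitrarily slowly growing factor.

**Theorem 2.** *Let $z\to\infty$ with $z\le\frac13\log_3q$. In either family, the following holds for all $f$ outside a set of probability $o(1)$. If $f$ is fixed and $\theta$ is uniform in $(0,1)$, then the law of $Z_f(q^\theta)$ is within $o(1)$ of the Gaussian law $\gamma_{V_z(f)}$.*

Here $Z_f(x)$ may be defined arbitrarily when $L<3$.

We do not locate the exceptional set. In particular, we do not obtain the limit law at a prescribed length such as $q^{1/3}$. Nor do we treat the window around $\sqrt q$ excluded by (1.2).

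Both theorems come from a statement that assumes only orthogonality. Call a random completely multiplicative $f$ with $|f|=1$ **$Q$-orthogonal** if $\mathbb Ef(m)\overline{f(n)}=\mathbf 1_{m=n}$ for $m,n\le Q$. Let $\varphi$ be one of
$$\varphi_0(v)=\mathbf 1_{v\le1},\quad\varphi_1(v)=\frac{\mathbf 1_{v>1}}v,\quad\varphi_2(v)=\frac{\sin2\pi v}{\pi v},\quad\varphi_3(v)=\frac{1-\cos2\pi v}{\pi v},$$
and put
$$Z_f^\varphi(x)=\frac{(\log_2x)^{1/4}}{\sqrt x}\sum_{n\le x\log x}f(n)\varphi(n/x).$$
We write $\operatorname{Law}_\nu$ for the distribution obtained by fixing $f$ and sampling $h$ from $\nu$.

**Theorem 3.** *Fix $\varphi$ and $0<\kappa<1$. Consider any sequence of data $(f,X,H,z,\nu)$ such that:*

* *$X,H,z\to\infty$, with $H\le(\log X)^{1-\kappa}$ and $z\le\log_3X$;*
* *$f$ is $X^{2+1/\log_2X}$-orthogonal;*
* *$\nu$ is a non-random probability measure on $[\log X,\log X+H]$, and $\nu(I)\le3(|I|/H)^\kappa$ for every interval with $|I|\ge1$.*

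*Then $d_{\rm BL}\big(\operatorname{Law}_\nu Z_f^\varphi(e^h),\gamma_{V_z(f)}\big)\to0$ in probability.*

### The method

In the model, Gaussian behaviour comes from the independence of $\alpha(p)$ at large primes. That is unavailable here, and we obtain it from the length instead.

By Perron's formula, $Z_f^\varphi(e^h)$ is a superposition of waves $e^{iuh}$. The frequencies that matter are those where an Euler product over small primes is nearly maximal. We show that this set is so thin and irregular that it has essentially no additive relations. Its different pieces therefore rotate independently as $h$ varies, whatever coefficients the large primes attach to them. Four moments then suffice to identify the variance.

The principle that a thin independent spectrum forces Gaussianity is familiar from the theorem of Foiaş and Strătilă [FS], although we do not use that theorem. Inserting a barrier into the Perron integral is an idea of Harper [H3]. Approximating barriers by short Dirichlet polynomials follows [ABR, H2, H3].

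## 2. Set-up and transfer to the model

Sections 2–5 prove Theorem 3. Put $h_0=\log X$ and
$$N=\lfloor\log_2X-(\log_2X)^{1/5}\rfloor,\quad N_0=2\lfloor N^{1/10}\rfloor,\quad B=e^{N_0},\quad W=N^{-2}\log X,$$
$$M=\lceil\log H\rceil,\qquad M_1=M-\lceil M^{7/10}\rceil,\qquad M_2=M+\lceil M^{9/10}\rceil.$$
Replace $H$ by $e^M$, which changes only constants. Let $y_0=1$, let $y_s=\exp(e^s)$ for $s\ge1$, and set
$$y=y_N,\qquad\delta=\prod_{p\le y}(1-1/p)\asymp e^{-N},\qquad\Lambda=\frac{\log X}{\log y}=\exp((1+o(1))N^{1/5}).$$
Then $N-M_2\gg N$, $H=o(W)$, and $B^C\log y=o(W)$ for every fixed $C$. Also $f$ is $X^2e^{7W}$-orthogonal. Throughout, $h\in[h_0,h_0+H]$.

Put $\phi(v)=e^{-v/2}\varphi(e^{-v})\ll e^{-|v|/2}$ and $g(u)=\int\phi(v)e^{-iuv}dv$. Then $g'\ll1$ and
$$|g(u)|^2=(1/4+u^2)^{-1}.$$
For $\varphi_0$ and $\varphi_1$ this is immediate. For $\varphi_2$ we have $g(u)=2(2\pi)^{-s}\Gamma(s)\cos(\pi s/2)/(1-s)$ with $s=\frac12+iu$, and the numerator has modulus one. For $\varphi_3$, replace the cosine by a sine.

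Define
$$P_s(u)=-\sum_{p\le y_s}\log\Big(1-\frac{f(p)}{p^{1/2+iu}}\Big),\qquad F_s=e^{P_s},\qquad R_s=s-\Re P_s,$$
and write $F=F_N$ and $\mathbf R=(R_1,\dots,R_N)$.

Call an integer *rough* if it has no prime factor $\le y$. The symbol $\sum^*$ denotes a sum over rough integers greater than $1$. Fix a smooth $\omega_0$ with $\mathbf 1_{[-2,2]}\le\omega_0\le\mathbf 1_{[-3,3]}$, and put
$$\omega(r)=\omega_0\Big(\frac{\log r-h_0}W\Big),\qquad G(u)=\sideset{}{^*}\sum_r\frac{\omega(r)f(r)}{r^{1/2+iu}}.$$

We write $\mathbb E_f,\mathbb P_f$ for the given law, and $\mathbb E_\alpha,\mathbb P_\alpha$ when $f$ is replaced by $\alpha$. Results proved for $f$ also hold for $\alpha$. The $\sigma$-algebra $\mathcal F_s$ is generated by the values at primes $p\le y_s$.

### Two standard estimates

The prime number theorem gives
$$\sum_{v<p\le v'}p^{-1-iu}\ll\frac1{|u|\log v}+(1+|u|)e^{-c\sqrt{\log v}}.\tag{2.1}$$

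**Lemma 4.** (a) *For any interval $I$ of length at most $2N$,*
$$\sideset{}{^*}\sum_r\frac1r\Big|\int_I\psi(u)r^{-iu}du\Big|^2\ll\delta\int_I|\psi|^2,\qquad\int_I\Big|\sideset{}{^*}\sum_r\frac{c_r}{r^{1+iu}}\Big|^2du\ll\delta\sideset{}{^*}\sum_r\frac{|c_r|^2}r.$$

(b) *Fix $k$, and let $K\ge2$. For $i\le k$, let $0\le r_i\le s_i\le K$ and $|u_i|\le K$. Suppose that $|u_i-u_j|\ge e^{-r_i}$ whenever $j<i$ and $r_i<s_i$. Then*
$$\mathbb E_\alpha\prod_i|F_{s_i}(u_i)/F_{r_i}(u_i)|^2\le K^{O_k(1)}\prod_ie^{s_i-r_i}.$$

*Proof.* (a) We may assume $I\subset[-N,N]$. By the upper bound sieve, $\sum^*1/r\ll\delta/N$ when $\log r$ is restricted to an interval of length $1/N$. On each such interval apply $\sup|c|^2\ll N\int(|c|^2+N^{-2}|c'|^2)$ to the Fourier transform $c$ of $\psi\mathbf 1_I$. Plancherel's theorem gives the first inequality, and the second is its dual.

(b) The prime $p$ contributes $\exp(p^{-1}|\sum_ip^{-iu_i}|^2+O(p^{-3/2}))$, where the sum is over $i$ with $y_{r_i}<p\le y_{s_i}$. The diagonal terms give $\prod e^{s_i-r_i}$ up to a constant. In each cross term, primes up to $e^K$ contribute $O(\log K)$ to the exponent, and the others contribute $O(1)$ by (2.1). ∎

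### Tame functions

A *phase of size $K$* is a function
$$\ell(f)=\Re\sum_{p\le y}\sum_{j\ge1}c_{p,j}f(p)^j,\qquad|c_{p,j}|\le Kp^{-j/2}.$$
Call a function $\Phi$ of $(f(p))_{p\le y}$ **tame** if, for some constant $C\ge1$, uniformly on the torus,
$$|\Phi|\le e^{CN},\qquad\Phi=\int e^{i\ell}\,d\sigma(\ell)+O(e^{-N^2/C}).$$
Here $\sigma$ is a complex measure of total variation at most $\exp(B^C)$ on phases of size $B^C$. For families of functions, the constants are required to be uniform.

Tameness is preserved by the following operations.

* Sums, products, conjugation, and integration over a parameter space of mass $e^{O(N)}$.
* The operator $\mathbb E_\alpha[\,\cdot\mid\mathcal F_s]$. It takes $e^{i\ell}$ to $ce^{i\ell'}$, where $|c|\le1$ and $\ell'$ is the part of $\ell$ with $p\le y_s$.
* The map $\Phi\mapsto e^{-\Phi}$, provided $0\le\Phi\le B^C$. For this, insert the integral approximating $\Phi$ into the Taylor polynomial of degree $\lceil10B^C\rceil$.

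For $\Omega\subset\mathbb R^N$ we define a smoothed indicator $\langle\Omega\rangle$. Take the indicator of the $\frac12$-neighbourhood, in the sup norm, of $\Omega\cap[-N^2,N^2]^N$. Convolve it in each variable with the probability density proportional to $\exp(-1/(1-4v^2))\mathbf 1_{|v|<1/2}$. Then $0\le\langle\Omega\rangle\le1$. The function equals $1$ on $\Omega\cap[-N^2,N^2]^N$, vanishes at distance more than $1$ from that set, and has bounded first partial derivatives.

This density belongs to the Gevrey class of order 2. Hence the Fourier transforms of $\langle\Omega\rangle(\mathbf v)$ and $e^{-v_N}\langle\Omega\rangle(\mathbf v)$ are bounded by $\exp(O(N^2)-c\sum_s|\theta_s|^{1/2})$. Fourier inversion, truncated to $|\theta_s|\le N^6$, shows that $\langle\Omega\rangle(\mathbf R(u)+\mathbf a)$ is tame for every non-random $\mathbf a$. Since $F=e^{N-R_N}e^{i\Im P_N}$, its product with $F(u)$ is also tame, provided that $\|\mathbf a\|_\infty\le N$ and the product is bounded by $e^{O(N)}$.

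The same argument in one variable shows that $V_z$ is tame, because the logarithm of its Euler product is a phase bounded by $O(\sqrt z)$. Also $V_z\le B$.

**Lemma 5 (transfer).** *Let $\Phi$ be tame, let $k\in\{0,1,2\}$, and let $\mathcal G=\prod_{i\le k}G(u_i)\overline{G(v_i)}$. Then, for some $c>0$,*
$$\mathbb E_f\Phi\mathcal G=\mathbb E_\alpha\Phi\mathcal G+O(e^{-cN^2}).$$

*Proof.* We have $\mathbb E_f|G|^4=\mathbb E_\alpha|G|^4\ll(\log X)^4=e^{O(N)}$. So the error term in $\Phi$ is harmless, and we consider a single $e^{i\ell}$.

Put $K=\lceil B^{4C}\rceil$. Delete the terms with $j>K$ from $\ell$, at a uniform cost $O(B^C2^{-K/2})$. Then use
$$\Big|e^{i\ell}-\sum_{j<2K}\frac{(i\ell)^j}{j!}\Big|\le\frac{\ell^{2K}}{(2K)!}.$$
In the remainder, bound $|\mathcal G|$ by an average of terms $|G(u)|^{2k}$. Every monomial that now occurs is $f(m)\overline{f(n)}$ with $m,n\le y^{2K^2}X^2e^{6W}\le X^2e^{7W}$. It therefore has the same mean under both laws.

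Under $\mathbb P_\alpha$, the functions $\ell$ and $G$ are independent, and Hoeffding's inequality gives $\|\ell\|_{2K}\ll B^C\sqrt{KN}$. Thus the two means of $e^{i\ell}\mathcal G$ differ by $O(e^{-K/4})$. Integrate against $\sigma$. ∎

In particular, for a fixed number of sets $\Omega_i\subset[-N^2,N^2]^N$, with $1$-neighbourhoods $\Omega_i^+$,
$$\mathbb P_f(\mathbf R(u_i)\in\Omega_i\ \forall i)\le\mathbb P_\alpha(\mathbf R(u_i)\in\Omega_i^+\ \forall i)+O(e^{-cN^2}).\tag{2.2}$$

### A regularity event

Fix a large constant $A$ and put $a_u=\log(A(1+u^2))$. Let $\mathcal E$ be the event that, for all $1\le s\le N$ and $|u|\le N$,
$$|P_s'(u)|\le A(s+|u|)e^s,\qquad|P_s(u)|\le N^{7/4},\qquad R_s(u)\ge-a_u-2\log(1+s).\tag{2.3}$$

**Lemma 6.** *We have $\mathbb P_f(\mathcal E^c)\ll1/A+o(1)$, with an absolute implied constant.*

*Proof.* Consider a unit interval $[m,m+1]\subset[-N,N]$ and put $k=s+|m|$. Orthogonality gives $\mathbb E_f|\sum_{p\le y}c_pf(p)|^{2k}\le k!(\sum|c_p|^2)^k$. Bounding higher prime powers trivially, we obtain $\|P_s^{(j)}(u)\|_{2k}\ll\sqrt k\,e^{js}$ for $j=1,2$. The fundamental theorem of calculus and Hölder's inequality give
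$$\mathbb E_f\sup_{[m,m+1]}|P_s'|^{2k}\le(1+2ke^s)(C\sqrt k\,e^s)^{2k}.$$
So the first bound in (2.3) fails on this interval with probability at most $(C'/A)^{2k}$. These probabilities sum to $O(A^{-2})$.

When the first bound holds, it suffices to check the other two, with a margin of $2$, at $O(Ake^s)$ grid points of $[m,m+1]$. At each point, the second fails with probability at most $e^{-N^2}$, since $\|P_s(u)\|_{2N^2}\ll N^{3/2}$. For the third, (2.2) and $\mathbb E_\alpha|F_s(u)|^2\ll e^s$ give the failure probability
$$O\big(e^{-s}A^{-2}(1+m^2)^{-2}s^{-4}+e^{-cN^2}\big).$$
Sum over the grid, $s$ and $m$. ∎

From now on, implied constants may depend on $A$ unless we say otherwise. A statement holds *in probability on $\mathcal E$* if it holds after multiplication by $\mathbf 1_{\mathcal E}$.

## 3. Pruning the Perron integral

A **cell** is an interval $[m/H,(m+1)/H)$ with $m\in\mathbb Z$. Put $\Delta=\lfloor e^{M-M_1}\rfloor/H\le e^{-M_1}$. From each interval $[m\Delta,(m+1)\Delta)$ contained in $[-M,M]$, delete the last $\lceil H\Delta/M\rceil$ cells. The remaining intervals $J$ are the **blocks**. They are separated by gaps of length at least $\rho:=\Delta/M$. Let $\mathcal B$ be their union.

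Put $b=N^{1/50}$. Let $\Omega_0$ be the set of vectors with $R_s\ge-2\log(1+s)$ for all $s$. Let $\Omega_1$ be the set of vectors satisfying:

1. $|R_s|\le M^{3/5}$ for $s\le M_2$, and $|R_s|\le N^2$ for all $s$;
2. for some $s\in(M,M_2]$, we have $R_r-R_s\ge M^{2/5}$ for every $r\in[M_1,M]$;
3. $R_s\ge b$ for $N_0/2\le s\le N$, and $R_N\ge N^{1/4}$.

Condition 1 makes the set of frequencies thin, condition 2 keeps them apart, and condition 3 controls fourth moments. Define
$$w_0(u)=\mathbf 1_{|u|\le N}\langle\Omega_0\rangle\big(\mathbf R(u)+(a_u,\dots,a_u)\big),\qquad w(u)=\mathbf 1_{\mathcal B}(u)\,w_0(u)\,\langle\Omega_1\rangle(\mathbf R(u)).$$
On $\mathcal E$ we have $w_0=\mathbf 1_{[-N,N]}$. Set
$$\mathcal A=N^{1/4}wFg,\qquad S_I(h)=\frac1{2\pi}\int_I\mathcal A(u)G(u)e^{iuh}du,\qquad S=\sum_JS_J.$$
Finally, let $\mu_0=w_0^2m_y^f$ and $\mu=w^2m_y^f$. We use the same letters for their densities, so $\mu(u)=\delta|\mathcal A(u)|^2/2\pi$.

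The functions $w_0(u)F(u)$ and $\mathcal A(u)$ are tame. All later applications of Lemma 5 are obtained by expanding these integrals.

We need a ballot estimate. The use of a correlation inequality in its proof follows [DSW].

**Lemma 7.** *Let $\xi_j$ be independent real variables with $\sum|\mathbb E\xi_j|\ll1$, $\operatorname{Var}\xi_j\asymp1$ and $\mathbb E\xi_j^6\ll1$. For $a\ge1$ put*
$$D_s=a+2\log(1+s)+\sum_{j\le s}\xi_j,\qquad\tau=\min\{s:D_s\le0\}.$$
*Then $\mathbb E[D_s;\tau>s]\ll a$ and $\mathbb P(\tau>s)\ll a/\sqrt s$.*

*Proof.* Call these quantities $e_s$ and $p_s$. Harris's inequality gives $e_s\ge p_s\mathbb ED_s^+$. Since $\mathbb ED_s^+\gg\sqrt s$ for large $s$, we have $p_s\ll(1+e_s)/\sqrt s$. Also
$$e_s=\mathbb ED_{s\wedge\tau}+\mathbb E[|D_\tau|;\tau\le s],\qquad\mathbb ED_{s\wedge\tau}\le a+O(1)+\sum_{j<s}\frac{2p_j}{j+1}.$$
Now $|D_\tau|\le|\xi_\tau|\le\tau^{1/4}+\sum_j|\xi_j|\mathbf 1_{|\xi_j|>j^{1/4}}$, and the last sum has bounded mean. Therefore
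$$1+e_s\ll a+\sum_{1\le j<s}j^{-3/4}p_j\ll a+\sum_{1\le j<s}j^{-5/4}(1+e_j).$$
Gronwall's inequality finishes the proof. ∎

**Lemma 8.** *We have $\mathbb E_\alpha\mu_0(\mathbb R)\ll1$ and $\mathbb E_\alpha(\mu_0-\mu)(\mathbb R)=o(1)$. Moreover,*
$$\mathbb E_\alpha[\mu(u)\mid\mathcal F_{M_2}]\ll Me^{-M_2}|F_{M_2}(u)g(u)|^2.\tag{3.1}$$

*Proof.* Fix $u$ and let $\widetilde{\mathbb P}=\delta|F(u)|^2\,\mathbb P_\alpha$. Under this probability measure the $\alpha(p)p^{-iu}$ are independent, with Poisson kernel densities. The term of $p$ in $\Re P_N(u)$ is $O(p^{-1/2})$, has mean $-\log(1-1/p)$, and has variance $\asymp1/p$. By Mertens' theorem, the increments $\xi_s=R_s-R_{s-1}$ have mean $O(e^{-s})$, variance $\asymp1$, and bounded exponential moments.

Apply Lemma 7 with $a=a_u+2$. If $w_0(u)\ne0$ then $\tau>N$, so $\mathbb E_\alpha\mu_0(u)\ll a|g(u)|^2$. This proves the first claim and shows that $u\notin\mathcal B$ contributes $o(1)$ to the second. Since $\log(1+s)$ is subadditive, Lemma 7 also gives
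$$\widetilde{\mathbb P}(\tau>N\mid\mathcal F_s)\ll\mathbf 1_{\tau>s}(1+D_s)(N-s)^{-1/2}.\tag{3.2}$$
Together with condition 1, this proves (3.1).

It remains to show that $\widetilde{\mathbb P}(\tau>N,\mathbf R\notin\Omega_1)=o(N^{-1/2})$ uniformly for $|u|\le M$. In this range $a\ll\log M$.

*Condition 1.* Its first part fails with probability $O(\exp(-M^{1/10}))$ by Bernstein's inequality. Apply (3.2) at $s=M_2$ and Cauchy–Schwarz. Its second part fails with probability $O(e^{-N})$.

*Condition 2.* If it fails, then
$$\max_{M_1\le r\le M}|R_r-R_M|>M^{2/5}\quad\text{or}\quad\min_{M<s\le M_2}(R_s-R_M)>-2M^{2/5}.$$
This event $E$ has probability $O(M^{-1/20})$, by Kolmogorov's inequality and Lemma 7. It is independent of $\mathcal F_{M_1}$. Hence
$$\widetilde{\mathbb E}[1+D_{M_2};\tau>M_2,E]\le\widetilde{\mathbb E}[1+D_{M_1};\tau>M_1]\,\widetilde{\mathbb P}(E)+\widetilde{\mathbb P}(\tau>M_1)\,\widetilde{\mathbb E}|D_{M_2}-D_{M_1}|\ll aM^{-1/20}.$$
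Apply (3.2) again.

*Condition 3.* Let $N'=N-\lfloor\sqrt N\rfloor$, and let $s_*$ be the first $s\ge N_0/2$ with $R_s<b$. Apply (3.2) at $s_*$, where $D_{s_*}\le2b$. The cases $s_*\le N/2$ and $N/2<s_*\le N'$ contribute respectively
$$O(abN_0^{-1/2}N^{-1/2})\quad\text{and}\quad O(abN^{-3/4}).$$
In every remaining case of failure with $\tau>N$, we have $|R_s|\le N^{1/4}$ for some $s\in(N',N]$. Outside an event of probability $O(1/N)$, this forces $|R_{N'}|\le N^{1/3}$. Given $\mathcal F_{\lfloor N/2\rfloor}$, the latter has probability $O(N^{-1/6})$ by the Berry–Esseen theorem. These cases therefore contribute $O(aN^{-2/3})$. ∎

**Lemma 9.** *Uniformly in $h$, we have $(N/\log h)^{1/4}Z_f^\varphi(e^h)-S(h)\to0$ in probability on $\mathcal E$.*

*Proof.* The first term equals $N^{1/4}\sum_{n\le he^h}f(n)n^{-1/2}\phi(h-\log n)$. Obtain $P^\flat$ from $P_N$ by keeping only prime powers $p^j$ with $j\le N^2$, and put $F^\flat=\sum_{k\le N^2}(P^\flat)^k/k!$. Write
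$$F^\flat(u)G(u)=\sum_n\beta_nf(n)n^{-1/2-iu}.$$
Then $0\le\beta_n\le1$, and $\beta_n=0$ unless $|\log n-h_0|\le4W$. Moreover, $\beta_n=1$ if $|\log n-h_0|\le W$ and $n$ has at most $N^2$ prime factors, counted with multiplicity. Integers up to $v$ have $O(\log_2v)$ prime factors on average, so
$$\sum_{\beta_n\ne1}n^{-1}|\phi(h-\log n)|^2\ll1/N.$$

Let $\phi_N$ be the inverse Fourier transform of $g\mathbf 1_{[-N,N]}$. Then $\|\phi-\phi_N\|_2^2\ll1/N$. The function $|\phi-\phi_N|^2$ has total variation $X^{o(1)}$ on $[-5W,5W]$, so
$$\sum_{\beta_n\ne0}n^{-1}|(\phi-\phi_N)(h-\log n)|^2\ll1/N.$$
The terms $n>he^h$ contribute $O(1/h)$ to $\sum n^{-1}|\phi(h-\log n)|^2$. By orthogonality, our sum differs from
$$\frac{N^{1/4}}{2\pi}\int_{-N}^NF^\flat(u)G(u)g(u)e^{iuh}du$$
by a quantity of mean square $O(N^{-1/2})$.

On $\mathcal E$, the second bound in (2.3) gives $F^\flat=w_0F+O(e^{-N^2/4})$ on $[-N,N]$. So we may replace $F^\flat$ by $w_0F$. Finally, by Lemmas 5, 4(a) and 8, replacing $w_0$ by $w$ causes an error of mean square $\ll\mathbb E_\alpha(\mu_0-\mu)(\mathbb R)+o(1)=o(1)$. ∎

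## 4. The variance

Let $\bar\mu=\mathbb E_\alpha[\mu\mid\mathcal F_{N_0}]$. This is a tame function of the values at primes $p\le y_{N_0}$, so it can also be evaluated at $f$. The barrier at $s=N_0$ gives $\bar\mu(\mathbb R)\le N^{O(1)}B\le B^2$.

**Lemma 10.** *We have*
$$\mathbb E_\alpha(\mu(\mathbb R)-\bar\mu(\mathbb R))^2+\sum_J\mathbb E_\alpha(\mu(J)-\bar\mu(J))^2=o(1).$$

*Proof.* For a large constant $C$, let $\mu^*(u)$ be $e^{-N}|F(u)|^2$ times the indicator of the conditions
$$|u|\le M,\qquad R_s(u)\ge-C\log N\ \ (s\le N),\qquad R_s(u)\ge b-1\ \ (N_0/2\le s\le N).$$
The derivative of $\mu(u)$ with respect to the increment $\xi_s(u)=R_s(u)-R_{s-1}(u)$ is $O(N^2\mu^*(u))$. For $y_{s-1}<p\le y_s$, the derivative of that increment with respect to $\arg\alpha(p)$ is $\Im(\alpha(p)p^{-1/2-iu})+O(1/p)$.

Apply the Poincaré inequality on the torus of variables $\alpha(p)$ with $y_{N_0}<p\le y$. Expand the squares and sum over each range $y_{s-1}<p\le y_s$ using (2.1). For any interval $I$, this gives
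$$\mathbb E_\alpha(\mu(I)-\bar\mu(I))^2\le N^{O(1)}\iint_{I^2}\frac{\mathbb E_\alpha\mu^*(u)\mu^*(v)}{1+B|u-v|}\,du\,dv.$$

Put $r=\min(N,\lceil\log^+(1/|u-v|)\rceil)$, and write $|F(v)|^2=e^{2r-2R_r(v)}|F(v)/F_r(v)|^2$. Lemma 4(b) gives $\mathbb E_\alpha\mu^*(u)\mu^*(v)\le N^{O(1)}e^r$, with an additional factor $e^{-2b}$ when $r\ge N_0/2$. When $r<N_0/2$, the denominator is at least $B^{1/2}$.

The pairs with a given $r$ have measure $O(N^2e^{-r})$. So the integral over $\mathbb R^2$ is at most $N^{O(1)}(e^{-2b}+B^{-1/2})$. This proves both assertions. ∎

**Lemma 11.** *Put $\mathcal V=\mu(\mathbb R)$. Then $\mathbb E_f\mathcal V\ll1$. Also, with an absolute implied constant,*
$$\mathbb E_f\min(1,|\mathcal V-V_z|^2)\ll1/A+o(1).$$

*Proof.* Lemmas 5, 8 and 10 give the first claim and $\mathbb E_f(\mathcal V-\bar\mu(\mathbb R))^2=o(1)$.

Let $Y=\bar\mu(\mathbb R)-V_z$. On $\mathcal E$ we have $\mu_0(\mathbb R)=m_y^f([-N,N])$. Under $\mathbb P_\alpha$, the omitted tail has mean $O(N^{-1/2})$, and $V_y-V_z\to0$ in probability by Theorem GW. Lemmas 8 and 10 therefore show that $Y\to0$ in $\mathbb P_\alpha$-probability on $\mathcal E$.

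Since $Y$ is tame and $Y\ll B^2$, the function $e^{-Y^2}$ is tame. Lemmas 5 and 6 give $\mathbb E_f(1-e^{-Y^2})\ll1/A+o(1)$, as required. ∎

**Lemma 12.** *Put $\Sigma(h)=\sum_J|S_J(h)|^2$. In $\mathbb P_f$-probability on $\mathcal E$,*
$$\int\Big(|\Sigma(h)-\mathcal V|+\sum_J|S_J(h)|^4\Big)d\nu(h)\to0.$$

*Proof.* Put
$$c_J(v)=\frac1{2\pi}\int_J\mathcal A(u)e^{iuv}du,\qquad\beta_J(r)=\omega(r)c_J(h-\log r).$$
Then $S_J=\sum^*f(r)r^{-1/2}\beta_J(r)$ and $\delta\|c_J\|_2^2=\mu(J)$. Define the tame function
$$\overline\Sigma=\mathbb E_\alpha[\Sigma\mid\mathcal F_N]=\sum_J\sideset{}{^*}\sum_r\frac{|\beta_J(r)|^2}r.$$

*Step 1: the conditional mean.* By the fundamental lemma of the sieve, the number of rough integers up to $v\ge\sqrt X$ is $\delta v(1+O(e^{-c\Lambda}))$. The functions $c_J,c_J'$ and the number of blocks are bounded by $e^{O(N)}$. Partial summation gives
$$\overline\Sigma=\delta\sum_J\int\omega(e^{h-v})^2|c_J(v)|^2dv+o(1).$$
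Here $\omega(e^{h-v})=1$ for $|v|\le W$. Integration by parts and Plancherel's theorem give
$$\int_{|v|>W}|c_J(v)|^2dv\ll W^{-1}\sum_{u\in\partial J}|\mathcal A(u)|^2+W^{-2}\int_J|\mathcal A'|^2,$$
with one-sided values at the endpoints.

On $\mathcal E$ we have $|\mathcal A|+e^{-N}|\mathcal A'|\le N^{O(1)}|w_0F|$ in each block. Lemma 5 gives $\mathbb E_f|w_0F|^2\ll1/\delta$. There are at most $Ne^N$ blocks, so
$$\mathbb E_f\mathbf 1_{\mathcal E}|\overline\Sigma-\mathcal V|\le N^{O(1)}e^N/W+o(1)=o(1).\tag{4.1}$$

*Step 2: the conditional variance.* For any set $\mathcal J$ of blocks, let $\mathcal K(r,r')=\sum_{J\in\mathcal J}\overline{\beta_J(r)}\beta_J(r')$. By orthogonality,
$$\operatorname{Var}_\alpha\Big(\sum_{J\in\mathcal J}|S_J|^2\,\Big|\,\mathcal F_N\Big)=\sum_{\substack{(m,n)=1\\mn>1}}\frac1{mn}\Big|\sum_d\frac{\mathcal K(dm,dn)}d\Big|^2,$$
where all variables are rough. Separate $d=1$ from $d>1$, and drop the coprimality condition. Since $\beta_J(1)=0$ and the blocks are disjoint, two applications of Lemma 4(a) bound the first part by $O(\sum_{\mathcal J}\mu(J)^2)$.

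In the second part we may assume $n>1$, by symmetry. Fix $m\le X^2$. Fourier inversion gives $\omega(r)=\int r^{i\theta}\varpi(d\theta)$, where $\varpi$ has bounded total variation. With $T_J(u)=\sum_d^*\overline{\beta_J(dm)}d^{-1-iu}$, we have
$$\sideset{}{^*}\sum_d\frac{\mathcal K(dm,dn)}d=\frac1{2\pi}\int n^{i\theta}\sum_{J\in\mathcal J}\int_J\mathcal A(u)e^{iuh}T_J(u-\theta)n^{-iu}\,du\,\varpi(d\theta).$$
By Minkowski's inequality and both forms of Lemma 4(a), the sum over $n$ of $1/n$ times its squared modulus is
$$\ll\|\mu\|_\infty\sup_\theta\sum_{\mathcal J}\int_J|T_J(u-\theta)|^2du\ll\delta\|\mu\|_\infty\sum_{\mathcal J}\sideset{}{^*}\sum_d\frac{|\beta_J(dm)|^2}d\ll\delta\|\mu\|_\infty\sum_{\mathcal J}\mu(J).$$
The sum of $1/m$ is $O(\Lambda)$. Condition 3 gives $\Lambda\delta\|\mu\|_\infty\ll\Lambda\sqrt N\exp(-2N^{1/4})=o(1)$.

Take $\mathcal J$ to be the set of all blocks, and then each single block. Using also $\mathbb E_\alpha[|S_J|^2\mid\mathcal F_N]\ll\mu(J)$, we obtain
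$$\mathbb E_\alpha\Big[(\Sigma-\overline\Sigma)^2+\sum_J|S_J|^4\,\Big|\,\mathcal F_N\Big]\ll\sum_J\mu(J)^2+o(1)\mathcal V.\tag{4.2}$$

*Step 3: transfer.* We have $\mu\le m_y^f$, the block lengths tend to zero, and $m_\infty$ is finite and non-atomic. Theorem GW therefore gives $\sum_J\mu(J)^2\to0$ in $\mathbb P_\alpha$-probability. By Lemma 10, the same holds for $\Gamma:=\sum_J\bar\mu(J)^2$. Since $e^{-\Gamma}$ is tame, $\Gamma\to0$ in $\mathbb P_f$-probability as well.

For any fixed $K\ge1$, multiply (4.2) by the tame function $e^{-K\Gamma}$. Since $\Gamma e^{-K\Gamma}\le1/K$, Lemmas 5 and 10 give
$$\mathbb E_f\,e^{-K\Gamma}\int\Big((\Sigma-\overline\Sigma)^2+\sum_J|S_J|^4\Big)d\nu\ll\frac1K+o(1).$$
As $K$ is arbitrary, the integral tends to zero in probability. Combine this with (4.1). ∎

## 5. Gaussian behaviour as the length varies

We now compute all moments of $S(h)$ with respect to $\nu$. The two lemmas of this section use only second moments of $G$.

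For a cell $j\subset\mathcal B$ with left endpoint $l_j$, expand
$$S_j(h_0+H\zeta)=e^{il_jH\zeta}\sum_{m\ge0}U_{j,m}\frac{\zeta^m}{m!},\qquad U_{j,m}=\frac1{2\pi}\int_j\mathcal A(u)G(u)e^{iuh_0}(iH(u-l_j))^mdu.\tag{5.1}$$
Define $U_j\ge0$ by $U_j^2=\sum_m|U_{j,m}|^2/m!$. The power series in (5.1) is $O(U_j)$ for $|\zeta|\le2$. Lemmas 4(a), 5 and 8 give
$$\mathbb E_\alpha[U_j^2\mid\mathcal F_N]\ll\mu(j),\qquad\mathbb E_f\sum_jU_j^2\ll1.\tag{5.2}$$
Call a cell **active** if $w$ does not vanish identically on it. Inactive cells have $U_j=0$.

**Lemma 13.** *We have $\mathbb E_f\mathbf 1_{\mathcal E}\sup_h\Sigma(h)\ll1$.*

*Proof.* Let $n_J$ be the number of active cells in $J$. By Cauchy–Schwarz,
$$\sup_h\Sigma(h)\ll\sum_Jn_J\sum_{j\subset J}U_j^2.$$
Fix $j\subset J$. Let $J^\circ=\{v\in J:\operatorname{dist}(v,j)\ge1/H\}$. For $v\in J^\circ$, put $r(v)=\lceil-\log\operatorname{dist}(v,j)\rceil\in[M_1,M]$. Define the tame function
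$$\Xi_j=M^2\sum_{M<s\le M_2}e^s\int_{J^\circ}\big\langle\{R_{r(v)}-R_s\ge M^{2/5}-3\}\big\rangle(\mathbf R(v))\,dv.$$

Each active cell contains a point where condition 2 holds for some $s$, with $M^{2/5}-2$ in place of $M^{2/5}$. On $\mathcal E$, the derivative bound in (2.3) shows that it persists, with $M^{2/5}-3$, on a subinterval of the cell of length $e^{-s}M^{-2}$. Hence $n_J\le3+\Xi_j$ on $\mathcal E$.

With $r=r(v)$, the integrand in $\Xi_j$ is
$$\ll\exp\big(2(R_r(v)-R_s(v)-M^{2/5})\big)=e^{-2M^{2/5}}e^{-2(s-r)}|F_s(v)/F_r(v)|^2.$$
For $u\in j$ we have $|u-v|\ge e^{-r}$. Thus (3.1) and Lemma 4(b), with $K=2M$, give
$$\mathbb E_\alpha\mu(u)\Xi_j\le M^{O(1)}e^{-2M^{2/5}}|g(u)|^2\int_{J^\circ}e^{r(v)}dv=o(1)|g(u)|^2,$$
since the last integral is $O(M)$. By (5.2) and Lemma 5, $\mathbb E_f\sum_jU_j^2(3+\Xi_j)\ll1$. ∎

Fix $k\ge1$ and signs $\epsilon_1,\dots,\epsilon_k$. Write $S^{(+)}=S$ and $S^{(-)}=\overline S$. Call a $k$-tuple of cells, or of points of $\mathcal B$, **balanced** if in every block the signs of its entries sum to zero.

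**Lemma 14.** *In $\mathbb P_f$-probability on $\mathcal E$,*
$$\sum_{(j_1,\dots,j_k)\ \mathrm{unbalanced}}\Big|\int\prod_iS_{j_i}^{(\epsilon_i)}(h)\,d\nu(h)\Big|\to0.$$

*Proof. Step 1: the Fourier transform of $\nu$.* Define
$$\Theta(v)=\sup_\psi\Big|\int e^{ivh}\psi\Big(\frac{h-h_0}H\Big)d\nu(h)\Big|,$$
where $\psi$ runs over entire functions bounded by $1$ on $|\zeta|\le2$. Then
$$\Theta(v')\le e^{2H|v-v'|}\Theta(v).\tag{5.3}$$
Cauchy's estimates give $\Theta\le\sum_m2^{-m}|\widehat\nu_m|$, where $d\nu_m=((h-h_0)/H)^md\nu$. For an interval $I$ of length $\rho$, majorising $\mathbf 1_I$ by a Fejér kernel gives
$$\frac1\rho\int_I|\widehat\nu_m|^2\ll\sup_h\nu([h-1/\rho,h+1/\rho])\ll(H\rho)^{-\kappa}.$$
Consequently, for every interval $I$ with $|I|\ge\rho$,
$$\int_I\Theta\ll\eta|I|,\qquad\eta:=\exp(-\kappa M^{7/10}/3).\tag{5.4}$$

*Step 2: removing the coefficients.* Let
$$\mathcal U=\{u\in\mathcal B:|R_s(u)|\le2M^{3/5}\ (s\le M),\ \|\mathbf R(u)\|_\infty\le N^2\}.$$
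On $\mathcal E$, condition 1 and (2.3) show that every active cell meets $\mathcal U$ in measure at least $1/(HM^2)$. By (5.1) and (5.3), for any points $u_i\in j_i$,
$$\Big|\int\prod_iS_{j_i}^{(\epsilon_i)}d\nu\Big|\ll_k\Theta\Big(\sum_i\epsilon_iu_i\Big)\prod_iU_{j_i}.$$
So the sum in the lemma is $O_k((\max_jU_j)^k\mathcal I)$, where
$$\mathcal I=(HM^2)^k\int_{\mathcal U^k,\ \mathrm{unbalanced}}\Theta\Big(\sum_i\epsilon_iu_i\Big)d\mathbf u.$$
By (5.2), $\max_jU_j$ is bounded in probability. It therefore suffices to show that $\mathbb E_f\mathcal I\to0$.

*Step 3: correlations of $\mathcal U$.* Put $d_1=1$. For $i>1$, let $d_i$ be $\min_{j<i}|u_i-u_j|$, truncated to $[1/H,1]$. Let $r_i=\lceil-\log d_i\rceil$. If $|R_s(u_i)|\le2M^{3/5}+1$ for all $s\le M$, then
$$|F_M(u_i)/F_{r_i}(u_i)|^2\ge\exp\big(2(M-r_i)-O(M^{3/5})\big).$$
By (2.2), Markov's inequality and Lemma 4(b),
$$\mathbb P_f(u_1,\dots,u_k\in\mathcal U)\le e^{O_k(M^{3/5})}\prod_i(Hd_i)^{-1}.$$
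The error in (2.2) has been absorbed, since it is smaller than $H^{-k}$. Thus
$$\mathbb E_f\mathcal I\le e^{O_k(M^{3/5})}\int_{\mathcal B^k,\ \mathrm{unbalanced}}\Theta\Big(\sum_i\epsilon_iu_i\Big)\frac{d\mathbf u}{d_1\cdots d_k}.\tag{5.5}$$

*Step 4: finding a free variable.* Join each index $i>1$ to an index $\pi(i)<i$ minimising $|u_i-u_{\pi(i)}|$. This gives one of $O_k(1)$ trees rooted at $1$. For each tree, use the variables $v_1=u_1$ and $v_i=u_i-u_{\pi(i)}$, with Jacobian one. Then $|v_i|\le2M$, each $d_i$ depends only on $v_i$, and
$$\sum_i\epsilon_iu_i=\sum_ie_iv_i,$$
where $e_i$ is the sum of the signs in the subtree rooted at $i$.

For an unbalanced tuple, there is an $i$ with $e_i\ne0$ such that $i=1$ or $|v_i|\ge\rho$. Indeed, suppose not, and cut all edges of length at least $\rho$. Every resulting component has sign sum zero and lies in a single block. The tuple would then be balanced.

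Integrate over this $v_i$ first. By (5.4) and dyadic decomposition, it contributes $O_k(M\eta)$. Every other variable contributes $\int dv_j/d_j\ll M$. So (5.5) is at most
$$\exp\big(O_k(M^{3/5})-\kappa M^{7/10}/3\big)=o(1).\qquad∎$$

**Proof of Theorem 3.** Fix integers $m,n\ge0$, and expand $\int S^m\overline S^{\,n}d\nu$ over cells. The unbalanced terms are negligible by Lemma 14. There are no balanced terms unless $m=n$. In that case, grouping cells into blocks shows that they sum to
$$\int\Big(m!\,\Sigma^m+O_m\Big(\mathbf 1_{m\ge2}\,\Sigma^{m-2}\sum_J|S_J|^4\Big)\Big)d\nu.$$
By Lemmas 11–13,
$$\int S^m\overline S^{\,n}d\nu-\mathbf 1_{m=n}\,m!\,\mathcal V^m\to0$$
in probability on $\mathcal E$.

Gaussian laws are determined by their moments, and $\mathcal V$ is bounded in probability. Hence $d_{\rm BL}(\operatorname{Law}_\nu S,\gamma_{\mathcal V})\to0$ in probability on $\mathcal E$. By Lemma 9, and since $\log h\sim N$, we may replace $S(h)$ by $Z_f^\varphi(e^h)$.

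Finally, $d_{\rm BL}(\gamma_v,\gamma_{v'})\le|v-v'|^{1/2}$. Apply Lemmas 6 and 11, and let $A\to\infty$. ∎

## 6. The arithmetic families

**Lemma 15.** *Let $f$ belong to (Z) or (C). Let $X,H,z,\nu$ be as in Theorem 3, with $X\le q^{1/2-1/\log_2q}$ and $z\le\frac12\log_3X$. Put either $x(h)=e^h$ or $x(h)=qe^{-h}$. Then*
$$d_{\rm BL}\big(\operatorname{Law}_\nu Z_f(x(h)),\gamma_{V_z(f)}\big)\to0\quad\text{in probability}.$$

*Proof.* In both cases $L=e^h\le\sqrt q$. Also $(X')^{2+1/\log_2X'}=o(q/\log q)$ for $X'\asymp X$, and $V_z(\bar f)=V_z(f)$.

A random character is $(q-1)$-orthogonal, after we redefine its value at the prime $q$ to be $1$. The function $n^{it}$ is $Q$-orthogonal if $t$ has the Fejér density with characteristic function $e^{it_0v}(1-Q|v|)_+$. The uniform density on $[t_0,t_0+Q]$ is bounded by an absolute constant times this density. So the conclusion of Theorem 3 also holds when $t$ is uniform on that interval. Taking $\varphi=\varphi_0$ settles the case $x(h)=e^h$.

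Now let $x=q/L$.

*Characters.* For non-principal $\chi$, Pólya's expansion [MV, §9.4] gives
$$\frac1{\sqrt x}\sum_{n\le x}\chi(n)=\frac{\epsilon_\chi}{\sqrt L}\sum_{m<q}\bar\chi(m)\varphi(m/L)+O\Big(\frac{\log q}{\sqrt x}\Big).$$
Here $\varphi=\varphi_2$ for even $\chi$ and $\varphi=\varphi_3$ for odd $\chi$. The factor $\epsilon_\chi$ has modulus one and does not depend on $x$. The terms $m>L\log L$ have mean square $O(1/\log L)$, and so remain negligible after normalisation.

Apply Theorem 3 to $\bar\chi$ with each of the two kernels, on the whole family. Rotation invariance of $\gamma_v$ removes the factor $\epsilon_\chi$.

*Zeta sums.* It suffices to treat $cq\le t\le q$ for each fixed $c>0$. Put $L_t=t/(2\pi x)\asymp L$. The approximate functional equation [T, Theorem 4.15] gives
$$\zeta(1+it)=\sum_{m\le L_t}m^{-1-it}+\frac1{\epsilon_t\sqrt{t/2\pi}}\sum_{n\le x}n^{it}+O(L^{-1}+q^{-1/2}),$$
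where $|\epsilon_t|=1+o(1)$ and $\epsilon_t$ does not depend on $x$. Also $\zeta(1+it)=\sum_{m\le q}m^{-1-it}+O(1/q)$ by [T, Theorem 4.11]. Therefore
$$\frac1{\sqrt x}\sum_{n\le x}n^{it}=\epsilon_t\sqrt{L_t}\sum_{L_t<m\le q}m^{-1-it}+O(L^{-1/2}).$$

Divide $[cq,q]$ into intervals $[t_0,t_0+Q]$ with $Q\asymp q/\log X$. On each, replace the range of summation by $L_{t_0}<m\le L_{t_0}\log L_{t_0}$. Expanding the square and integrating termwise shows that the error has mean square
$$\ll\frac1{\log X}+\frac LQ\sum_{m\ne m'\le q}\frac1{mm'|\log(m/m')|}\ll\frac1{\log X}.$$
Moreover, $L_t/L_{t_0}=1+o(1)$.

Apply Theorem 3 to $n^{-it}$ and $\varphi_1$, with $\nu$ translated by $\log(t_0/2\pi q)=O(1)$ and with $\kappa/2$ in place of $\kappa$. The convergence is uniform in $t_0$, because Theorem 3 holds for arbitrary sequences of data. ∎

**Proof of Theorem 2.** Cover all but a proportion $o(1)$ of $[0,\frac12\log q]$ by disjoint intervals of length $\sqrt{\log q}$ contained in
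$$\Big[\frac{\log q}{\log_2q},\ \Big(\frac12-\frac1{\log_2q}\Big)\log q\Big].$$
Apply Lemma 15 to the uniform measure on each, with $\kappa=1/3$ and both choices of $x(h)$. The expected distances to $\gamma_{V_z(f)}$ tend to zero uniformly. Average, using the convexity of $d_{\rm BL}$. ∎

**Proof of Theorem 1.** Treat $x<\sqrt q$ and $x>\sqrt q$ separately, using the parameter $h=\log L>1$. Passing between dyadic intervals in $x$ and unit intervals in $h$ changes only constants.

The $\varepsilon$-ball about $\mathcal L$ contains a weak neighbourhood defined by finitely many bounded real Lipschitz functions. It therefore suffices to fix such a function $\psi$, taken with either sign, and a number $\eta>0$. Call $k\ge1$ *bad* if
$$\mathbb E\,\psi(Z_f(x(h_k)))>\int\psi\,d\mathcal L+\eta\tag{6.1}$$
for some $h_k\in[k,k+1)$ with $x(h_k)$ satisfying (1.2). Let $\mathrm{bad}(I)$ be the number of bad integers in $I$.

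Put $\kappa=\varepsilon/2$. Call a set $I$ of consecutive positive integers *short* if $|I|\le(\min I)^{1-\kappa}$. We claim that
$$\mathrm{bad}(I)\ll|I|^\kappa\quad\text{for all short }I,\text{ uniformly in }q.\tag{6.2}$$

Suppose not. Then $\mathrm{bad}(I)/|I|^\kappa\to\infty$ along some sequence of pairs $(q,I)$. Replace $I$ by a subinterval that maximises this ratio; it is still short. Put $H=|I|$ and $\log X=\min I$. Then $H,X,q\to\infty$.

Let $\nu$ be uniform on the points $h_k$, for bad $k\in I$. A real interval of length $l\ge1$ meets at most $3l$ of the intervals $[k,k+1)$. By maximality, its $\nu$-measure is at most $(3l/H)^\kappa$. So Lemma 15 applies.

For fixed $z$, the vector $(f(p))_{p\le z}$ becomes equidistributed on the torus. By Theorem GW, we may therefore let $z\to\infty$ so slowly that $V_z(f)$ converges in distribution to $V_\infty$. Lemma 15 then gives
$$\int\mathbb E\,\psi(Z_f(x(h)))\,d\nu(h)=\mathbb E\int\psi\,d\gamma_{V_z(f)}+o(1)=\int\psi\,d\mathcal L+o(1).$$
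This contradicts (6.1), and proves (6.2).

Finally, any $H$ consecutive positive integers can be partitioned into $O_\kappa(H^\kappa)$ short sets. For those exceeding $H$, use pieces of length at most $\lfloor H^{1-\kappa}\rfloor$. For the others, first split dyadically and then cut each range in the same way. By (6.2), at most $O(H^{2\kappa})=O(H^\varepsilon)$ of the integers are bad. ∎
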